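\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,mathrsfs,fullpage}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}

\newcommand{\Zz}{\mathbf{Z}}
\newcommand{\Rr}{\mathbf{R}}
\newcommand{\Ff}{\mathbf{F}}
\newcommand{\Pp}{\mathbf{P}}
\newcommand{\Ee}{\mathbf{E}}
\newcommand{\Sn}{\mathscr{S}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\rho}{\varrho}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\mods}[1]{\,(\mathrm{mod}\,{#1})}
\newcommand{\demi}{{\textstyle{\frac{1}{2}}}}
\DeclareMathOperator{\Kl}{Kl}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\diag}{diag}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Root twists and toroidal averages of degree four}
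\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2010]{11M06, 11F66, 11L05, 37A17}
\keywords{$L$-functions, toroidal family, fourth moment, Kloosterman
sums, toric congruences, horocycles}

\begin{abstract}
  We bound, with a power saving, the fourth moment of Dirichlet
  $L$-functions modulo a prime~$q$ twisted by $\chi(\rho)$, for every
  residue class~$\rho$ of large height. The same holds for the second
  moment of twists of holomorphic cusp forms. This answers a question of
  Fouvry, Kowalski and Michel. We deduce asymptotic formulas for the
  averages of $|L(\demi,\chi^a)|^4$ and of
  $L(\demi,f\otimes\chi^a)L(\demi,g\otimes\chi^{-a})$ for all~$a$, and
  the Lindel\"of bound on average along all cosets of index up to a
  power of~$q$.
\end{abstract}

\maketitle

\section{Introduction}

A toroidal family, in the sense of Fouvry, Kowalski and
Michel~\cite{FKM}, is obtained by restricting tuples of Dirichlet
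characters to an algebraic subgroup. For one character $\chi$ modulo a
prime~$q$, the associated averages involve products of values
$L(\demi,\chi^{a})$ or $L(\demi,f\otimes\chi^a)$. Products of two
Dirichlet $L$-values were evaluated in~\cite{FKM}, and products of three
are studied in~\cite{FKMS}.

Degree four is the limit of what is known even for the family of all
characters, where the asymptotic formulas with power saving are due to
Young~\cite{young} for Dirichlet $L$-functions, and to Kowalski, Michel
and Sawin~\cite{KMS}, building on~\cite{BFKMM}, for cusp forms. These
works and~\cite{moments} cover the exponents $a=1$ and $a=2$ in the
following statement. We obtain all exponents.

Throughout, $f$ and $g$ are fixed holomorphic Hecke cusp forms of
level~$1$.

\begin{theorem}[Fourth toroidal moment]\label{th-1}
  There exists an absolute constant $c>0$ such that the following
  formulas hold for any fixed integer $a\geq 1$ and all primes~$q$.
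  \par
  \emph{(1)} We have
  $$
  \frac{1}{q-1}\sum_{\chi\mods{q}}|L(\demi,\chi^a)|^4
  =P(\log q)+O(q^{-c/a}),
  $$
  where $P$ is a polynomial of degree~$4$ which depends only on the
  parity of~$a$.
  \par
  \emph{(2)} We have
  $$
  \frac{1}{q-1}\sum_{\chi\mods{q}}
  L(\demi,f\otimes\chi^a)L(\demi,g\otimes\chi^{-a})
  =P_{f,g}(\log q)+O(q^{-c/a}),
  $$
  where the polynomial $P_{f,g}$ depends only on $f$, $g$ and the parity
  of~$a$. It has degree~$1$ if $f=g$ and is constant otherwise.
\end{theorem}

To explain what lies behind this result, let
\begin{align*}
  M(\rho)&=\frac{1}{q-1}\sum_{\chi\mods{q}}\chi(\rho)|L(\demi,\chi)|^4,\\
  M_{f,g}(\rho)&=\frac{1}{q-1}\sum_{\chi\mods{q}}\chi(\rho)
  L(\demi,f\otimes\chi)L(\demi,g\otimes\bar\chi)
\end{align*}
for $\rho\in\Ff_q^{\times}$. The averages in Theorem~\ref{th-1} are the
sums of these quantities over the $a$-th roots of unity in~$\Ff_q$.
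Twisted moments have been computed when $\rho$ is a quotient of two
integers bounded by a small power of~$q$
(see~\cite{hough,zacharias,moments}). A root of unity is usually not of
this form. Indeed, define the \emph{height} of $\rho$ by
$$
s(\rho)=\min\{\max(|m|,|n|)\,\mid\, (m,n)\in\Zz^2\setminus\{0\},\
m\equiv\rho n\mods{q}\}.
$$
Then $s(\rho)\leq \sqrt q$ for all~$\rho$, and the elements of order $3$
or~$4$ already have height $\asymp\sqrt q$. Our main result applies to
all heights.

\begin{theorem}[Arbitrary twists]\label{th-2}
  There exists an absolute constant $\delta>0$ such that, for any
  $\eps>0$, any prime~$q$ and any $\rho\in\Ff_q^{\times}$, we have
  $$
  |M(\rho)|+|M_{f,g}(\rho)|\ll q^{\eps}s(\rho)^{-1/5}+q^{-\delta},
  $$
  where the implicit constant depends only on $f$, $g$ and~$\eps$.
\end{theorem}

If $\rho$ is a root modulo~$q$ of a fixed irreducible polynomial
$F\in\Zz[X]$ of degree $d\geq 2$, then $s(\rho)\gg q^{1/d}$, because
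$m\equiv\rho n$ implies that $q$ divides the non-zero integer
$n^dF(m/n)$. Hence $M(\rho)\ll q^{-c/d}$. Bounding this ``root twist'' is
the first of the two problems with which~\cite{FKM} ends.

The uniformity in $\rho$ also allows the index of the subgroup to grow.

\begin{corollary}\label{cor-coset}
  There exists an absolute constant $c>0$ such that, for any prime~$q$
  and any coset $C$ of a subgroup of index $\leq q^c$ in the group of
  characters modulo~$q$, we have
  $$
  \frac{1}{|C|}\sum_{\chi\in C}|L(\demi,\chi)|^4\ll q^{\eps},\qquad
  \frac{1}{|C|}\sum_{\chi\in C}|L(\demi,f\otimes\chi)|^2\ll q^{\eps}.
  $$
\end{corollary}

\begin{remark}
  (1) The difficulty in Theorem~\ref{th-2} is the toric congruence
  \begin{equation}\label{eq-toric}
    \rho n_1n_2\equiv n_3n_4\mods{q},\qquad n_i\asymp\sqrt q.
  \end{equation}
  It has about $q$ solutions, and we need an error term
  $O(q^{1-\delta})$. Poisson summation returns a problem of the same
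  size, and multiplicative characters give an error slightly larger than
  the main term~\cite{ACZ}. For $\rho$ of small height, \eqref{eq-toric}
  is a shifted convolution problem with few shifts, but this structure
  is lost when $s(\rho)\asymp\sqrt q$. In that range we know of no
  earlier bound for $M(\rho)$ or $M_{f,g}(\rho)$ which tends to zero.

  (2) We write \eqref{eq-toric} as the correlation of two functions of
  $t\in\Ff_q$, which count the representations of $t$ and of $\rho t$ as
  fractions. On short intervals of values of~$t$, the first function
  follows a horocycle, so it exhibits only polynomially many patterns.
  The second behaves like a sequence of independent random variables.
  Two such functions cannot correlate. Boxes of other shapes are handled
  by lattice point counting and by expansion in $\SL_2(\Ff_q)$.

  (3) The value of $\delta$ given by the proof is very small, and we do
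  not compute it.
\end{remark}

After a discussion of related work, we prepare three ingredients: a
bound for bilinear forms with Kloosterman sums (Section~\ref{sec-exp}),
some counting results (Section~\ref{sec-count}), and an equidistribution
theorem for pairs of lattices (Section~\ref{sec-equi}). The proof of
Theorem~\ref{th-2} starts in Section~\ref{sec-begin}, and is then
completed separately for cusp forms and for Dirichlet $L$-functions. The
last section contains the deduction of the other statements.

\subsection*{Notation}

The letter $q$ denotes a prime, which we may assume to be large, and
$\eps$ is an arbitrarily small positive number on which implicit
constants may depend. We write $\Ee_t$ for the average over $t\in\Ff_q$,
and $\Ee_{w<W}$ for the average over the integers $0\leq w<W$. We put
$$
\eps(\chi)=\frac{1}{\sqrt q}\sum_{x\in\Ff_q^{\times}}\chi(x)e\Bigl(\frac xq\Bigr),
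\qquad
\Kl_2(n)=\frac{1}{\sqrt q}\sum_{x\in\Ff_q^{\times}}e\Bigl(\frac{x+n\bar x}{q}\Bigr).
$$
The divisor function is $\tau(n)$, and the normalized Hecke eigenvalues
of $f$ satisfy $|\lambda_f(n)|\leq\tau(n)$ by Deligne's theorem. For a
lattice $x\subset\Rr^2$, we denote by $\ell(x)$ the length of a shortest
non-zero vector. For $t\in\Ff_q$, we let
$$
\Lambda_t=\{(m,n)\in\Zz^2\,\mid\, m\equiv tn\mods{q}\},\qquad
x_t=q^{-1/2}\Lambda_t,
$$
so that $x_t$ has covolume~$1$. Vectors are viewed as columns when
matrices act on them.

\section{Prospective and related works}

\begin{enumerate}
\item The second moment of $L(\demi,\chi)$ over subgroups of growing
  index was studied by Munsch and Shparlinski~\cite{MS}. Petrow and
  Young~\cite{PY} proved the Lindel\"of bound for the fourth moment
  along cosets of the group of characters modulo a suitable divisor
  of~$q$. Their subgroups do not exist when $q$ is prime.

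\item The joint equidistribution of $(x_t,x_{\rho t})$ as
  $s(\rho)\to\infty$ is the subject of the ``unipotent mixing''
  paper of Blomer and Michel~\cite{BM}; see also Assing~\cite{assing}
  for general moduli. Their tools are sieve bounds for shifted
  convolution sums, which save a power of $\log q$, and the joinings
  theorem of Einsiedler and Lindenstrauss~\cite{EL}. We need a power
  of~$q$, and we prove such an estimate in Section~\ref{sec-equi}. It
  controls only the boxes close to \eqref{eq-toric}, whereas a central
  value involves boxes of all shapes.

\item Section~\ref{sec-equi} rests on two classical ideas. One is the
  shearing of nearby horocycles, due to Ratner~\cite{ratner}. The other
  is Furstenberg's disjointness of independent and deterministic
  processes~\cite{furstenberg}, used as in the deduction of Sarnak's
  conjecture from Chowla's~\cite{sarnak}. Proposition~\ref{pr-join} is
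  of the same nature as the effective versions of Ratner's theorem of
  Lindenstrauss, Mohammadi, Wang and Yang~\cite{LMW,LMY}. We give a
  direct proof, which is short because an elementary count
  (Proposition~\ref{pr-pair}) is available in our situation.

\item The use of expansion in $\SL_2(\Ff_q)$ for modular hyperbolas and
  Kloosterman sums is due to Bourgain~\cite{bourgain} and
  Shkredov~\cite{shkredov}, and Section~\ref{sec-exp} follows their
  method. For $a=1$, the best error term in Theorem~\ref{th-1}\,(2) is
  that of Blomer and Pascadi~\cite{BP}.

\item We do not treat the averages of
  $L(\demi,f\otimes\chi^a)L(\demi,g\otimes\chi^b)$ with $a+b\not=0$,
  which are also proposed in~\cite{FKM}. The root number then
  oscillates, and the linearity of $t\mapsto\rho t$, which is essential
  for us, is lost. It would also be interesting to allow Maass forms and
  arbitrary levels in Theorem~\ref{th-2}.
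\end{enumerate}

\section{Exponential sums}\label{sec-exp}

We use the flattening lemma of Bourgain and
Gamburd~\cite[Prop.\,2]{BG}: for any small $\gamma>0$, there exists
$\gamma'>0$ with the following property. Let $q$ be large, and let $\nu$
be a symmetric probability measure on $\SL_2(\Ff_q)$ such that
$\|\nu\|_\infty<q^{-\gamma}$, $\|\nu\|_2>q^{-3/2+\gamma}$ and
$(\nu*\nu)(G_0)<q^{-\gamma}$ for all proper subgroups~$G_0$. Then
$\|\nu*\nu\|_2<q^{-\gamma'}\|\nu\|_2$.

\begin{proposition}\label{pr-kl}
  For any $\eta>0$, there exists $\delta>0$ such that
  $$
  \sum_{1\leq m,n\leq q^{1-\eta}}\alpha_m\beta_n\Kl_2(\rho mn)
  \ll q^{1/2-\delta}\|\alpha\|_2\|\beta\|_2
  $$
  for all $\rho\in\Ff_q^{\times}$ and all complex numbers $\alpha_m$,
  $\beta_n$, with an implicit constant depending only on~$\eta$.
\end{proposition}

\begin{proof}
  Define two functions on $\Pp^1(\Ff_q)$ by
  $$
  A(x)=\frac1{\sqrt q}\sum_m\alpha_me\Bigl(\frac{mx}{q}\Bigr),\qquad
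  B(x)=\frac1{\sqrt q}\sum_n\beta_ne\Bigl(\frac{\rho n\bar x}{q}\Bigr),
  $$
  with $A(\infty)=B(0)=0$. They have mean zero and norms $\|\alpha\|_2$
  and $\|\beta\|_2$, and our sum is $\sqrt q\sum_xA(x)B(x)$.

  Let $J=\lfloor q^{\eta}/6\rfloor$, and put
  $u_h=(\begin{smallmatrix}1&h\\0&1\end{smallmatrix})$ and
  $v_h=(\begin{smallmatrix}1&0\\h/\rho&1\end{smallmatrix})$. For
  $m\leq q^{1-\eta}$, the real part of $\Ee_{h<J}e(hm/q)$ is at least
  $1/2$. Dividing the coefficients by these averages, we can write
  $A(x)=\Ee_{h<J}A'(u_hx)$ and $B(x)=\Ee_{h<J}B'(v_hx)$, where $A'$ and
  $B'$ have mean zero and norms at most $2\|\alpha\|_2$ and
  $2\|\beta\|_2$. Let $\mu$ be the distribution of $u_hv_{h'}^{-1}$ for
  $0\leq h,h'<J$, and let $\pi$ be the representation of $\SL_2(\Ff_q)$
  on functions of mean zero on $\Pp^1(\Ff_q)$. It suffices to show that
  $\|\pi(\mu)\|\leq q^{-\delta}$.

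  Let $G_0$ be a proper subgroup. The groups $\{u_h\}$ and $\{v_h\}$
  have prime order and generate $\SL_2(\Ff_q)$. So either $G_0$ meets
  $\{v_h\}$ trivially, or it contains $\{v_h\}$ and meets $\{u_h\}$
  trivially. In both cases, each left coset of $G_0$ has $\mu$-measure
  at most $1/J$. The same is then true for the symmetric measure
  $\nu=\check\mu*\mu$ and for its convolution powers. We apply the
  flattening lemma repeatedly, with $\gamma=\min(\eta/2,1/10)$, and find
  $r\ll_\eta1$ such that $\|\nu^{*r}\|_2\leq q^{-3/2+\gamma}$.
  Non-trivial irreducible representations have dimension at least
  $(q-1)/2$, so the Plancherel formula gives
  $$
  \|\pi(\mu)\|^{4r}=\|\pi(\nu^{*r})\|^2\leq
  \frac{2q^3}{q-1}\|\nu^{*r}\|_2^2\leq q^{-1/2}.\qedhere
  $$
\end{proof}

\section{Counting solutions of congruences}\label{sec-count}

\subsection{Linear congruences}

Let $\Lambda\subset\Rr^2$ be a lattice of covolume~$V$. If its points in
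a symmetric convex body of area $A$ do not lie on a line, their number is
$\ll A/V$. Consequently
\begin{equation}\label{eq-ball}
  |\{v\in\Lambda\,\mid\,0<|v|\leq R\}|\ll \frac{R^2}{V}+\frac{R}{\ell(\Lambda)}.
\end{equation}
Similarly, for $M,N>0$, we have
\begin{equation}\label{eq-box}
  |\{(m,n)\in\Lambda_\rho\,\mid\,0<|m|\leq M,\ 0<|n|\leq N\}|
  \ll\frac{MN}{q}+\Bigl(\frac{MN}{s(\rho)}\Bigr)^{1/2}.
\end{equation}
Indeed, points on a line are multiples of a vector $(m_0,n_0)$, and if
any of them is counted, then $|m_0n_0|\geq s(\rho)$. We also note that
$s(\pm\rho^{\pm1})=s(\rho)$, and that $s(v\rho)\geq s(\rho)/|v|$ for
integers $0<|v|<q$.

\subsection{Pairs of fractions with a given difference}

Let $T,\Delta\geq1$. By a \emph{$(T,\Delta)$-set}, we mean the set of
the classes in $\Ff_q$ of the fractions $m/n$ with $n\in I$ and
$|m/n-z|\leq\Delta$, where $z$ is a real number with $|z|\leq\Delta T$,
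and $I\subset(0,\Delta\sqrt{q/T}]$ is an interval of length at most
$Y=\Delta q^{1/2}T^{-3/2}$. If $\Delta$ is small, such a set has density
at most about $T^{-2}$.

\begin{proposition}\label{pr-pair}
  Let $T\leq q^{1/10000}$ and $\Delta\leq T^{1/10}$. Let
  $\xi\in\Ff_q^\times$ satisfy $s(\xi)\geq q^{1/100}$. For any
  $(T,\Delta)$-sets $\mathscr T$ and $\mathscr T'$, we have
  $$
  |\{t\in\mathscr T\,\mid\,t+\xi\in\mathscr T'\}|\ll\Delta^6q^{1+\eps}T^{-4}.
  $$
\end{proposition}

\begin{proof}
  We may assume that $T$ is large. Note that $s(\xi)\geq T^{100}$. We
  count the corresponding quadruples $(m,n,m',n')$. Put
  $$
  r=(n,n'),\qquad N=\frac{nn'}{r},\qquad D=\frac{m'n-mn'}{r},\qquad
  \sigma=z'-z.
  $$
  Then
  \begin{equation}\label{eq-DN}
    (D,N)\in\Lambda_\xi,\qquad |D-\sigma N|\leq2\Delta N,\qquad
    N\leq\frac{\Delta^2q}{Tr}.
  \end{equation}
  Given $(n,n',D)$, the possible pairs $(m,m')$ differ by multiples of
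  $(n/r,n'/r)$, so there are $O(\Delta r)$ of them.

  \textbf{Case 1.} Suppose that $R<r\leq2R$ with $R\geq T^8$. The vector
  $(D,N)$ has length $\ll Tq/R$, and $n$ and $n'$ divide~$N$. By
  \eqref{eq-ball}, the contribution is
  $$
  \ll q^{\eps}\Delta R\Bigl(\frac{T^2q}{R^2}+\frac{Tq}{Rs(\xi)}\Bigr)
  \ll q^{1+\eps}T^{-5}.
  $$

  \textbf{Case 2.} Fix $r\leq T^8$, and write $n=rn_1$, $n'=rn_1'$. Let
  $\beta=(\xi-\sigma)/q$, where $\xi$ is lifted to~$\Zz$, and let
  $\omega=2\Delta^3/(Tr)<1/2$. By \eqref{eq-DN}, the integer $D$ is
  determined by~$N$, and $\|\beta rn_1n_1'\|\leq\omega$, where
  $\|\cdot\|$ is the distance to~$\Zz$. We majorize this condition by a
  Fej\'er kernel and sum over $n_1'$. The number of pairs $(n_1,n_1')$
  is then
  $$
  \ll\omega\frac{Y^2}{r^2}+\max_{1\leq h\leq T^9}
  \sum_{1\leq n\leq\sqrt q}\min\Bigl(\sqrt q,\frac1{\|h\beta n\|}\Bigr).
  $$
  The terms with $\|h\beta n\|\geq T^{30}/\sqrt q$ contribute at most
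  $qT^{-30}$. For the other terms we have
  $\|\xi hn/q\|\ll T^{30}/\sqrt q$, so that $hn$ is the second
  coordinate of a vector of $\Lambda_\xi$ of length $\ll T^{30}\sqrt q$.
  By \eqref{eq-ball}, there are $\ll\sqrt q\,T^{-30}$ such~$n$, and they
  contribute $O(qT^{-30})$ as well. In total, this case gives
  $$
  \ll\sum_{r\leq T^8}\Delta r\Bigl(\frac{\Delta^5q}{T^4r^3}
  +\frac{q}{T^{30}}\Bigr)\ll\frac{\Delta^6q}{T^4}.\qedhere
  $$
\end{proof}

\section{Equidistribution of pairs of lattices}\label{sec-equi}

\subsection{Statement}

Let $G=\SL_2(\Rr)$, and let $X=G/\SL_2(\Zz)$ be the space of lattices of
covolume~$1$, with its invariant probability measure. In this section
only, the letter $g$ denotes an element of~$G$. Put
$$
u(w)=\begin{pmatrix}1&w\\0&1\end{pmatrix},\qquad
a(y)=\begin{pmatrix}e^{y/2}&0\\0&e^{-y/2}\end{pmatrix},
$$
so that $x_{t+w}=u(w)x_t$ for $w\in\Zz$. For a function $\phi$ on~$X$, we
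use the Lipschitz norm
$$
\Sn(\phi)=\sup_x|\phi(x)|+\sup_{x,\ g\not=1}
\frac{|\phi(gx)-\phi(x)|}{\|g-1\|}.
$$
It is submultiplicative, and $\Sn(\phi\circ h)\leq\|h\|^2\Sn(\phi)$ if
$\det h=\pm1$.

\begin{theorem}\label{th-mix}
  There exists an absolute constant $\delta_0>0$ such that, for all
  $\rho\in\Ff_q^\times$,
  $$
  \Ee_t\,\phi(x_t)\psi(x_{\rho t})-\int\phi\int\psi\ll
  s(\rho)^{-1/5}\|\phi\|_2\|\psi\|_2+q^{-\delta_0}\Sn(\phi)\Sn(\psi).
  $$
\end{theorem}

We use two standard consequences of spectral theory. The first is the
mixing bound
\begin{equation}\label{eq-mixing}
  \int\phi\cdot(\psi\circ u(w))-\int\phi\int\psi
  \ll(1+|w|)^{-1/2}\Sn(\phi)\Sn(\psi).
\end{equation}
Since $L^2_0(X)$ is tempered, this follows from~\cite{CHH} by summing
over $\mathrm{SO}_2$-types.

For the second, let $X_N\simeq G/\Gamma_0(N)$ be the space of pairs
$(x,x')\in X^2$ such that $x\subset N^{-1/2}x'$ with cyclic quotient of
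order~$N$, with its invariant probability measure. Then
\begin{equation}\label{eq-hecke}
  \int_{X_N}\phi(x)\psi(x')-\int\phi\int\psi\ll N^{-1/5}\|\phi\|_2\|\psi\|_2,
  \qquad \|T_q\|_{L^2_0(X_N)}\ll q^{-1/5},
\end{equation}
with absolute constants, where $q\nmid N$ and $T_q$ is the average over
the $q+1$ Hecke neighbours. Both bounds follow from the exponent $1/4$
towards the Ramanujan conjecture (see~\cite{COU}).

\subsection{Small heights}

\begin{lemma}\label{lm-small}
  For any $\rho\in\Ff_q^\times$, with $s=s(\rho)$, we have
  $$
  \Ee_t\,\phi(x_t)\psi(x_{\rho t})-\int\phi\int\psi\ll
  s^{-1/5}\|\phi\|_2\|\psi\|_2+s^3q^{-1/15}\Sn(\phi)\Sn(\psi).
  $$
\end{lemma}

\begin{proof}
  Let $(r,r')\in\Lambda_\rho$ be a vector attaining the height. Its
  entries are non-zero and coprime, and $N=|rr'|$ satisfies
  $s\leq N\leq s^2$ and $q\nmid N$. Let $h=N^{-1/2}\diag(r,r')$, and
  define $F(x,x')=\phi(x)\psi(hx')$ on~$X_N$. Its Lipschitz norm is at
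  most $S=s\,\Sn(\phi)\Sn(\psi)$.

  We have $\Zz^2\cap\diag(r,r')^{-1}\Lambda_{\rho t}=\Lambda_t$. Hence
  the points $(x_t,h^{-1}x_{\rho t})$ are $q$ of the $q+1$ neighbours of
  $p=(\Zz^2,h^{-1}\Zz^2)\in X_N$, and our average is $T_qF(p)+O(S/q)$.
  The function $T_qF$ also has Lipschitz norm at most~$S$. Since
  $X_N\to X$ has degree at most $N^2$, the set
  $\{gp\mid\|g-1\|\leq\eta\}$ has measure $\gg\eta^3N^{-2}$ for
  $\eta\leq1$. Averaging over this set and using \eqref{eq-hecke}, we
  get
  $$
  T_qF(p)-\int F\ll S(\eta+N\eta^{-3/2}q^{-1/5}).
  $$
  We take $\eta=q^{-1/15}$, and evaluate $\int F$ by \eqref{eq-hecke}.
\end{proof}

\subsection{Shearing}

Fix a right-invariant Riemannian distance $d$ on~$G$. For $W\geq1$, let
$D_W=a(-\log W)$, and define the distance
$d_W(g,g')=W\,d(D_Wg,D_Wg')$. If $h=g'g^{-1}$, then
\begin{equation}\label{eq-dist}
  d_W(g,g')\asymp|h_{12}|+W|h_{11}-1|+W|h_{22}-1|+W^2|h_{21}|
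\end{equation}
as soon as one of the two sides is at most~$W$. The set
$\{\|g\|\leq R\}$ has Haar measure $\ll R^2$. Comparing volumes, we see
that for $0<\eta\leq1$,
\begin{equation}\label{eq-pack}
  \text{an $\eta$-separated subset of $\{\|g\|\leq R\}$ for $d_W$ has
    $\ll R^2(W/\eta)^3$ elements.}
\end{equation}

For each $t$, we use a reduced basis to write $x_t=g_t\Zz^2$ with
$\|g_t\|\ll1/\ell(x_t)$. For $W\leq\sqrt q$ and $\eta\leq1$, we have
\begin{equation}\label{eq-cusp}
  |\{t\in\Ff_q\,\mid\,\ell(D_Wx_t)\leq\eta\}|\ll\eta^2q,
\end{equation}
since any such $t$ is the class of a fraction $m/n$ with
$|m|\leq\eta\sqrt{qW}$ and $1\leq n\leq\eta\sqrt{q/W}$.

\begin{lemma}\label{lm-shear}
  Let $W$ be large, and suppose that $A=d_W(g,g')\leq\sqrt W$. There
  exists a real polynomial $p$ of degree $\leq2$, whose largest
  coefficient in absolute value is $\asymp A$, such that
  $$
  \psi(u(w)g'\Zz^2)=\psi\bigl(u(p(w/W))\,u(w)g\Zz^2\bigr)
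  +O\Bigl(\Sn(\psi)\frac{A(1+A)}{W}\Bigr)
  $$
  for $0\leq w\leq W$. In particular, if $A\leq1$, then
  $\psi(u(w)g'\Zz^2)-\psi(u(w)g\Zz^2)\ll A\,\Sn(\psi)$.
\end{lemma}

\begin{proof}
  With $h=g'g^{-1}$, we have
  $$
  u(w)hu(-w)=\begin{pmatrix}
    h_{11}+h_{21}w&h_{12}+(h_{22}-h_{11})w-h_{21}w^2\\
    h_{21}&h_{22}-h_{21}w\end{pmatrix}.
  $$
  Let $p(w/W)$ be the upper right entry. By \eqref{eq-dist}, the
  coefficients of $p$ are $O(A)$, and this matrix is
  $u(p(w/W))+O(A/W)$. This gives the formula. Moreover $\det h=1$
  implies that $h_{11}+h_{22}-2\ll A^2/W^2$, so that
  $W|h_{ii}-1|\leq W|h_{22}-h_{11}|+O(A/\sqrt W)$. By \eqref{eq-dist}
  again, some coefficient of $p$ is $\gg A$.
\end{proof}

\subsection{Additive shifts}

\begin{proposition}\label{pr-join}
  For any $k\geq1$, there exists $\eta_k>0$ with the following property.
  If $\xi_1,\ldots,\xi_k\in\Ff_q$ are distinct and
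  $s(\xi_i-\xi_j)\geq q^{1/100}$ for $i\not=j$, then
  $$
  \Ee_t\prod_{i=1}^k\psi_i(x_{t+\xi_i})-\prod_{i=1}^k\int\psi_i
  \ll_k q^{-\eta_k}\prod_{i=1}^k\Sn(\psi_i).
  $$
\end{proposition}

\begin{proof}
  The case $k=1$ is Lemma~\ref{lm-small} with $\rho=1$ and $\psi=1$: in
  that case $\int F=\int\phi$ in its proof, so the first error term is
  absent. Let $k\geq2$ and argue by induction, allowing all constants to
  depend on~$k$. By multilinearity, we may assume that each $\psi_i$ is
  real, has mean zero and satisfies $\Sn(\psi_i)\leq1$. Put
  $$
  \Psi(t)=\prod_{i=2}^k\psi_i(x_{t+\xi_i}),\qquad
  F(t)=\psi_1(x_{t+\xi_1})\Psi(t).
  $$
  Let $K=\lfloor q^{\gamma}\rfloor$, where $\gamma>0$ is small enough in
  terms of~$k$, and define
  \begin{gather*}
    U=K^{8k+28},\qquad J=(6k-1)(8k+35),\qquad
    W_j=UK^{7+j}\quad(0\leq j\leq J),\\
    T=W_J=W_0^{6k},\qquad\theta=K^{-1/(111+2k+2J)},\qquad B=\theta^{-12}.
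  \end{gather*}
  In particular $B\leq K^{1/9}$, and we may assume that
  $T\leq q^{1/10000}$. Up to changing the sign of $\psi_1$, it suffices
  to derive a contradiction, for large~$q$, from the assumption
  $\Ee_tF(t)\geq\theta$.

  \textbf{Step 1} (short averages). For
  $\sigma=(\sigma_2,\ldots,\sigma_k)\in\Rr^{k-1}$, let
  $\varphi_i=\psi_i\cdot(\psi_i\circ u(\sigma_i))$ and
  $$
  \Psi_\sigma(t)=\prod_{i=2}^k\varphi_i(x_{t+\xi_i}),\quad
  m_\sigma=\prod_{i=2}^k\int\varphi_i,\quad
  \mathscr E(t)=\sup_{|\sigma_i|\leq K^3}
  |\Ee_{v<U}\Psi_\sigma(t+v)-m_\sigma|.
  $$
  For $|\sigma_i|\leq K^3$, we have $\Sn(\varphi_i)\ll K^6$. We expand
  the square below, apply the induction hypothesis to the functions
  $\varphi_i$ and $\varphi_i\cdot(\varphi_i\circ u(v-v'))$, and then use
  \eqref{eq-mixing}. This gives
  $$
  \Ee_t|\Ee_{v<U}\Psi_\sigma(t+v)-m_\sigma|^2\ll
  K^{12}U^{-1/2}+q^{-\eta_{k-1}}(K^{12}U^2)^k\ll K^{-4k-2}
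  $$
  if $\gamma$ is small enough. Both $\Psi_\sigma(t)$ and $m_\sigma$ are
  $O(1)$-Lipschitz in~$\sigma$. Summing over a grid of mesh $1/K$, which
  has $O(K^{4k})$ points, we obtain $\Ee_t\mathscr E(t)\ll1/K$.

  \textbf{Step 2} (points which correlate at all scales). By the maximal
  ergodic theorem for $t\mapsto t+1$, the sum of $F(t)-\theta/2$ over
  those $t$ for which $\Ee_{w<W}F(t+w)<\theta/2$ for some $W$ is not
  positive. Since $F\leq1$, at least $\theta q/2$ values of $t$ satisfy
  \begin{equation}\label{eq-all}
    \Ee_{w<W}F(t+w)\geq\theta/2\quad\text{for all integers }W\geq1.
  \end{equation}
  By Step~1 and \eqref{eq-cusp}, all but $O(\theta^2q)$ values of $t$
  satisfy
  \begin{equation}\label{eq-generic}
    \Ee_{w<W_j}\mathscr E(t+w)\leq\theta^3,\qquad
    \ell(x_{t+\xi_i})\geq\theta,\qquad\ell(D_Tx_{t+\xi_i})\geq\theta
  \end{equation}
  for all $i$ and~$j$. Hence the set $\mathscr A$ of those $t$ which
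  satisfy \eqref{eq-all} and \eqref{eq-generic} has at least
  $\theta q/4$ elements.

  \textbf{Step 3} (almost orthogonality). Put
  $$
  \partial_j(t,t')=\max_{2\leq i\leq k}d_{W_j}(g_{t+\xi_i},g_{t'+\xi_i}).
  $$
  We claim that if $t,t'\in\mathscr A$ and $1\leq j\leq J$ satisfy
  $\partial_{j-1}(t,t')\leq2B$ and $\partial_j(t,t')\geq B$, then
  \begin{equation}\label{eq-orth}
    \Ee_{w<W_j}\Psi(t+w)\Psi(t'+w)\ll\theta^3.
  \end{equation}
  Write $W=W_j\geq UK^7$. By \eqref{eq-dist}, we have
  $\partial_j(t,t')\ll K^2B$. Lemma~\ref{lm-shear} provides polynomials
  $p=(p_2,\ldots,p_k)$ with coefficients $o(K^3)$ such that the
  left-hand side of \eqref{eq-orth} is
  $$
  \Ee_{w<W}\Psi_{p(w/W)}(t+w)+O(1/K).
  $$
  We replace $w$ by $w+v$ and average over $v<U$, at the cost of
  $O(U/W)$. Since $p((w+v)/W)=p(w/W)+O(K^3U/W)$, the expression becomes
  $$
  \Ee_{w<W}m_{p(w/W)}+O\bigl(\Ee_{w<W}\mathscr E(t+w)+1/K\bigr)
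  =\Ee_{w<W}m_{p(w/W)}+O(\theta^3).
  $$
  Some $p_i$ has a coefficient $\gg B$. As it has degree at most~$2$, we
  have $|p_i(w/W)|\geq B^{1/2}$ outside a proportion $O(B^{-1/4})$ of
  the integers $w<W$. For these $w$, we get $m_{p(w/W)}\ll B^{-1/4}$
  from \eqref{eq-mixing}, because $\psi_i$ has mean zero. Since
  $B^{-1/4}=\theta^3$, the claim follows.

  \textbf{Step 4} (covering). By \eqref{eq-pack}, we can split
  $\mathscr A$ into $O(\theta^{-8}T^3)$ cells, on each of which
  $g_{t+\xi_1}$ stays in a $d_T$-ball of radius $\theta^2$. Fix a
  cell~$\mathscr C$. By Lemma~\ref{lm-shear}, there is a sequence $b(w)$
  with $|b(w)|\leq1$ such that $\psi_1(x_{t+w+\xi_1})=b(w)+O(\theta^2)$
  for $t\in\mathscr C$ and $0\leq w<T$. Thus \eqref{eq-all} gives
  $$
  \Ee_{w<W_j}b(w)\Psi(t+w)\geq\theta/4
  \qquad(t\in\mathscr C,\ 0\leq j\leq J).
  $$
  Suppose that $n$ elements of $\mathscr C$ satisfy pairwise the
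  assumptions of Step~3 for some~$j$. Summing this inequality over them
  and using Cauchy's inequality and \eqref{eq-orth}, we find that
  $n^2\theta^2/16\leq n+O(n^2\theta^3)$. Hence $n\leq32\theta^{-2}$.

  Let $n_j$ be the largest size of a subset of $\mathscr C$ which is
  $B$-separated for~$\partial_j$. Then $\mathscr C$ is covered by $n_j$
  balls of radius $B$ for $\partial_j$, and we have just shown that
  $n_j\leq32\theta^{-2}n_{j-1}$. Moreover
  $n_0\ll(\theta^{-2}W_0^3)^k=\theta^{-2k}T^{1/2}$ by \eqref{eq-pack}.
  Therefore $\mathscr A$ is covered by
  \begin{equation}\label{eq-cover}
    O(\theta^{-8-2k-2J}T^{7/2})
  \end{equation}
  sets of the form
  $$
  \mathscr B(t_0)=\{t\,\mid\,d_T(g_{t_0+\xi_i},g_{t+\xi_i})\leq B
  \text{ for }i=1,2\},\qquad t_0\in\mathscr A.
  $$

  \textbf{Step 5} (conclusion). Fix $t_0\in\mathscr A$ and
  $i\in\{1,2\}$. By \eqref{eq-generic}, the lattice $D_Tx_{t_0+\xi_i}$
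  has a basis of vectors of length $\ll1/\theta$. As it has
  covolume~$1$, it contains a vector $v$ with $|v|\ll1/\theta$ and
  $v_2\gg\theta$. For $t\in\mathscr B(t_0)$, the lattice
  $D_Tx_{t+\xi_i}$ is its image by a matrix $1+O(B/T)$. So there is
  $(m,n)\in\Lambda_{t+\xi_i}$ with
  $$
  \Bigl(\frac{m}{\sqrt{qT}},\,n\sqrt{\frac Tq}\Bigr)
  =v+O\Bigl(\frac{B}{\theta T}\Bigr),\qquad\text{hence}\qquad
  \frac mn=\frac{Tv_1}{v_2}+O(B\theta^{-4}).
  $$
  This means that $t+\xi_i$ lies in a $(T,\Delta)$-set which depends
  only on $t_0$ and~$i$, with $\Delta=\theta^{-17}\leq T^{1/10}$.
  Proposition~\ref{pr-pair}, with $\xi=\xi_2-\xi_1$, gives
  $|\mathscr B(t_0)|\ll\theta^{-102}q^{1+\eps}T^{-4}$. Combined with
  \eqref{eq-cover}, this leads to
  $$
  \theta q\ll|\mathscr A|\ll\theta^{-110-2k-2J}q^{1+\eps}T^{-1/2},
  $$
  that is, $T^{1/2}\ll Kq^{\eps}$. Since $T\geq K^4$, this is false for
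  small $\eps$ and large~$q$.
\end{proof}

\subsection{Proof of Theorem~\ref{th-mix}}

If $s(\rho)\leq q^{1/50}$, we apply Lemma~\ref{lm-small}, since
$3/50<1/15$. Suppose that $s(\rho)>q^{1/50}$. By linearity and the case
$k=1$ of Proposition~\ref{pr-join}, we may assume that $\phi$ and $\psi$
are real, with Lipschitz norms at most~$1$, and that $\int\psi=0$. Let
$\eta=\min(\eta_1,\ldots,\eta_{18})$ and
$V=\lfloor q^{\min(\eta/9,1/100)}\rfloor$. We have
$$
\Ee_t\,\phi(x_t)\psi(x_{\rho t})
=\Ee_t\Ee_{v<V}\phi(u(v)x_t)\psi(x_{\rho t+\rho v}).
$$
By \eqref{eq-cusp}, the $t$ with $\ell(x_t)\leq1/V$ contribute
$O(V^{-2})$. By \eqref{eq-pack} and Lemma~\ref{lm-shear}, there is a set
$\mathscr P$ of $O(V^8)$ real sequences, bounded by~$1$, such that for
any other~$t$ the sequence $(\phi(u(v)x_t))_{v<V}$ is uniformly within
$O(1/V)$ of an element of~$\mathscr P$. H\"older's inequality gives
$$
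\Ee_t\,\phi(x_t)\psi(x_{\rho t})\ll\frac1V+
\Bigl(\sum_{b\in\mathscr P}\Ee_t
\bigl(\Ee_{v<V}b(v)\psi(x_{t+\rho v})\bigr)^{18}\Bigr)^{1/18}.
$$
We expand the power. There are $O(V^9)$ tuples $(v_1,\ldots,v_{18})$ in
which no value occurs exactly once. To any other tuple we apply
Proposition~\ref{pr-join}, with the distinct values of $\rho v_i$ as
shifts and powers of $\psi$ as functions. This is possible because
$s(\rho(v-v'))\geq s(\rho)/V\geq q^{1/100}$ for $v\not=v'$, and the main
term vanishes. Each $b$ therefore contributes
$O(V^{-9}+q^{-\eta})=O(V^{-9})$, and the whole expression is
$O(V^{-1/18})$. \qed

\section{Beginning of the proof}\label{sec-begin}

\subsection{Theta functions}

We express the central values as integrals of theta functions, which has
the advantage that all pieces satisfy exact functional equations. Let
$$
w_0(x)=c_0x^2(2\pi x^2-3)e^{-\pi x^2},\quad
w_1(x)=c_1xe^{-\pi x^2},\quad
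w_f(x)=c_fx^{(k_f-1)/2}e^{-2\pi x},
$$
where $k_f$ is the weight of~$f$, and the real constants are chosen so
that $\int_0^\infty w(x)x^{-1/2}dx=1$ in each case. For $\kappa=0$
or~$1$, the function $w_\kappa$ has parity $(-1)^\kappa$, its Fourier
transform is $i^{-\kappa}w_\kappa$, and
$w_\kappa(0)=\int_{\Rr}w_\kappa=0$.

For $y\in\Rr$ and $\chi(-1)=(-1)^\kappa$, we define
$$
\Theta(y,\chi)=\sum_{n\geq1}\frac{\chi(n)}{(\sqrt q\,e^y)^{1/2}}
w_\kappa\Bigl(\frac{n}{\sqrt q\,e^y}\Bigr),\qquad
\Theta_f(y,\chi)=\sum_{n\geq1}\frac{\lambda_f(n)\chi(n)}{(qe^y)^{1/2}}
w_f\Bigl(\frac{n}{qe^y}\Bigr).
$$
For $\chi\not=1$, the classical functional equations
(see~\cite[Ch.\,4 and 14]{IK}) take the form
\begin{equation}\label{eq-fe}
  \Theta(y,\chi)=i^{-\kappa}\eps(\chi)\Theta(-y,\bar\chi),\qquad
  \Theta_f(y,\chi)=i^{k_f}\eps(\chi)^2\Theta_f(-y,\bar\chi),
\end{equation}
and the Mellin transform gives
\begin{equation}\label{eq-int}
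  L(\demi,\chi)=\int_{\Rr}\Theta(y,\chi)dy,\qquad
  L(\demi,f\otimes\chi)=\int_{\Rr}\Theta_f(y,\chi)dy.
\end{equation}
Estimating trivially for $y\leq0$ and using \eqref{eq-fe}, we get
\begin{equation}\label{eq-decay}
  \Theta(y,\chi)\ll qe^{-|y|},\qquad\Theta_f(y,\chi)\ll q^2e^{-|y|}
  \qquad(\chi\not=1).
\end{equation}

The form $f$ defines a function on $X$ by
$\phi_f(h\Zz^2)=c_f(f|_{k_f}h^{-1})(i)$ for $h\in G$. Since $f$ is
cuspidal, we have $\int\phi_f=0$ and $\Sn(\phi_f)\ll1$. From
$x_t=u(t)a(\log q)\Zz^2$ and the Fourier expansion of~$f$, we obtain
\begin{equation}\label{eq-phif}
  \phi_f(a(y)x_t)=\sum_{n\geq1}\frac{\lambda_f(n)}{(qe^y)^{1/2}}
  w_f\Bigl(\frac{n}{qe^y}\Bigr)e\Bigl(-\frac{nt}{q}\Bigr).
\end{equation}
For the trivial character modulo~$q$, it follows that
$\Theta_f(y,1)=\phi_f(a(y)x_0)-\Ee_t\phi_f(a(y)x_t)\ll1$. We also have
$\Theta(y,1)\ll1$, because $\sum_{n\geq1}w_0(n/N)\ll\min(N,1/N)$ by
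Poisson summation. So the trivial character may be added to, or removed
from, any average of theta functions or central values below, at the
cost of $O(1/q)$.

\subsection{Unbalanced ranges}

We fix $\eta=\min(\delta_0/11,1/100)$, with $\delta_0$ as in
Theorem~\ref{th-mix}, and we put $H=q^\eta$.

We say that a sequence $(\alpha_m)_{m\geq1}$ has \emph{length} $M$ if
$\alpha_m\ll_A\tau(m)M^{-1/2}(1+m/M)^{-A}$ for all $A>0$, and we write
$\alpha(\chi)=\sum\alpha_m\chi(m)$. Thus $\Theta_f(y,\chi)$ comes from a
sequence of length $qe^y$. For characters of a given parity,
$\Theta(y,\chi)\Theta(y',\chi)$ comes from a sequence of length
$qe^{y+y'}$.

\begin{lemma}\label{lm-off}
  Let $\alpha$ and $\beta$ have lengths $M,N\in[q^{-20},q^{20}]$.
  \par
  \emph{(1)} If $MN\leq q^2/H$, then
  $$
  \frac1{q-1}\sum_{\chi}\chi(\rho)\alpha(\chi)\beta(\bar\chi)
  \ll q^{\eps}(H^{-1/2}+s(\rho)^{-1/2}).
  $$
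  \par
  \emph{(2)} If $M,N\leq q/H$, then, for some absolute constant
  $\delta_1>0$,
  $$
  \frac1{q-1}\sum_{\chi}\chi(\rho)\eps(\chi)^2
  \alpha(\bar\chi)\beta(\bar\chi)\ll q^{-\delta_1}.
  $$
  Both bounds remain true if the parity of $\chi$ is fixed.
\end{lemma}

\begin{proof}
  Up to a negligible error, we may assume that $m\leq q^\eps M$ and
  $n\leq q^\eps N$. By orthogonality, the first average is the sum of
  $\alpha_m\beta_n$ over $(n,m)\in\Lambda_\rho$ with $q\nmid mn$, and we
  apply \eqref{eq-box}. The second is
  $q^{-1/2}\sum\alpha_m\beta_n\Kl_2(\bar\rho mn)$, and we apply
  Proposition~\ref{pr-kl} with $\eta/2$, noting that
  $\|\alpha\|_2\|\beta\|_2\ll q^\eps$. To fix the parity, we combine the
  bounds for $\rho$ and $-\rho$.
\end{proof}

\section{Proof of Theorem~\ref{th-2} for cusp forms}

Let
$$
C(y_1,y_2)=\frac1{q-1}\sum_{\chi\not=1}\chi(\rho)
\Theta_f(y_1,\chi)\Theta_g(-y_2,\bar\chi).
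$$
By \eqref{eq-int} and \eqref{eq-decay}, $M_{f,g}(\rho)$ is the integral
of $C$ over $|y_j|\leq5\log q$, up to $O(1/q)$. It is therefore enough
to prove, in this range and for some absolute $\delta>0$, that
\begin{equation}\label{eq-goal}
  C(y)\ll q^{\eps}s(\rho)^{-1/5}+q^{-\delta}.
\end{equation}

Applying \eqref{eq-fe} to both factors exchanges $(f,y_1)$ with
$(g,y_2)$, up to a sign. We may thus assume that $y_1\leq y_2$.

\textbf{Case 1.} If $y_2-y_1\geq\log H$, we apply
Lemma~\ref{lm-off}\,(1).

\textbf{Case 2.} If $y_1\geq\log H$, we apply \eqref{eq-fe} to the first
factor. The lengths become $qe^{-y_1}$ and $qe^{-y_2}$, and
Lemma~\ref{lm-off}\,(2) applies. If $y_2\leq-\log H$, we do the same with
the second factor and take the complex conjugate.

\textbf{Case 3.} Otherwise $|y_1|,|y_2|\leq2\log H$. By orthogonality and
\eqref{eq-phif}, we have
$$
C(y_1,y_2)=\Ee_t\,\phi_g(a(-y_2)x_t)\,\phi_f(a(y_1)x_{-\rho t})
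+O(q^{-1+\eps}),
$$
where the error accounts for the trivial character and for the terms in
which both variables are divisible by~$q$. The functions
$\phi_g\circ a(-y_2)$ and $\phi_f\circ a(y_1)$ have mean zero, bounded
$L^2$-norms and Lipschitz norms $\ll H^2$. Theorem~\ref{th-mix} gives
$C(y_1,y_2)\ll s(\rho)^{-1/5}+H^4q^{-\delta_0}$, which proves
\eqref{eq-goal}. \qed

\section{Proof of Theorem~\ref{th-2} for Dirichlet $L$-functions}

\subsection{Reduction to the balanced range}

Fix $\kappa\in\{0,1\}$, write $w=w_\kappa$, and now let
$$
C(y)=\frac1{q-1}\sum_{\substack{\chi\not=1\\\chi(-1)=(-1)^\kappa}}
\chi(\rho)\Theta(y_1,\chi)\Theta(y_2,\chi)
\Theta(-y_3,\bar\chi)\Theta(-y_4,\bar\chi)
$$
for $y\in\Rr^4$. As before, it suffices to prove \eqref{eq-goal} for
$|y_j|\leq5\log q$. By \eqref{eq-fe}, the summand is equal to both
\begin{equation}\label{eq-sym}
  (-1)^\kappa\chi(\rho)\overline{\eps(\chi)}^{\,2}\prod_j\Theta(y_j,\chi)
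  \quad\text{and}\quad
  (-1)^\kappa\chi(\rho)\eps(\chi)^2\prod_j\Theta(-y_j,\bar\chi).
\end{equation}
So $C$ is symmetric, and we may assume that
$y_1\leq y_2\leq y_3\leq y_4$.

If $y_3+y_4-y_1-y_2\geq\log H$, we apply Lemma~\ref{lm-off}\,(1). If
$y_1+y_2\geq\log H$, we apply Lemma~\ref{lm-off}\,(2) to the second
expression in \eqref{eq-sym}. If $y_3+y_4\leq-\log H$, we apply it to the
conjugate of the first. In the remaining case, we have
$y_4-y_1\leq\log H$, $2y_1\leq\log H$ and $2y_4\geq-\log H$. We can
therefore assume that $|y_j|\leq2\log H$ for all~$j$.

\subsection{The balanced range}

For $0<r\leq1$ and $x\in X$, let
$$
E_r(x)=\frac1r\sum_{v\in x}w\Bigl(\frac{v_1}{r}\Bigr)w\Bigl(\frac{v_2}{r}\Bigr).
$$
The term $v=0$ vanishes, so $E_r(x)\ll1/\ell(x)$ by \eqref{eq-ball},
uniformly in~$r$. The first derivatives of $E_r$ along $G$ are sums of
the same type, and satisfy the same bound. Moreover $\int E_r=0$ by
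Siegel's mean value formula.

We put
$$
r=e^{(y_1-y_3)/2},\quad r'=e^{(y_2-y_4)/2},\quad
b=a(-y_1-y_3),\quad b'=a(y_2+y_4),
$$
so that $r,r'\leq1$. We claim that
\begin{equation}\label{eq-geom}
  16\,C(y)=\Ee_t\,E_r(bx_t)E_{r'}(b'x_{\rho t})+O(1/q).
\end{equation}
Indeed, write the two factors on the right as sums over
$(n_1,n_3)\in\Lambda_t$ and $(n_4,n_2)\in\Lambda_{\rho t}$. The terms
with some $|n_j|\geq q$ are negligible, so up to $O(1/q)$ the average is
$$
\frac{1}{qrr'}\sum_{\substack{0<|n_j|<q\\\rho n_1n_2\equiv n_3n_4\mods q}}
w\Bigl(\frac{n_1}{\sqrt q\,e^{y_1}}\Bigr)
w\Bigl(\frac{n_2}{\sqrt q\,e^{y_2}}\Bigr)
w\Bigl(\frac{n_3}{\sqrt q\,e^{-y_3}}\Bigr)
w\Bigl(\frac{n_4}{\sqrt q\,e^{-y_4}}\Bigr).
$$
On the other hand, $2\Theta(y,\chi)$ is the corresponding sum over all
$n\in\Zz$, and that sum vanishes for characters of the other parity.
Orthogonality then gives the same expression for $16\,C(y)$.

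The functions $E_r$ are unbounded, and we must truncate them. Let $\omega$
be a Lipschitz function with values in $[0,1]$, equal to $0$ on $[0,1/2]$
and to $1$ on $[1,\infty)$. Put $E_r^\flat(x)=E_r(x)\omega(H\ell(x))$.
The set $\{\ell(x)\leq z\}$ has measure $\ll z^2$, so
\begin{equation}\label{eq-trunc}
  \int E_r^\flat\ll\frac1H,\qquad\|E_r^\flat\|_2^2\ll\log q,\qquad
  \Sn(E_r^\flat)\ll H.
\end{equation}

We estimate the effect of this truncation on \eqref{eq-geom}. The term
$t=0$ is negligible, since it requires $q\mid n_1$. Consider the
$t\not=0$ with $\ell(bx_t)\asymp z$ and $\ell(b'x_{\rho t})\asymp z'$.
There are $O(\log^2q)$ dyadic ranges, with $z,z'\ll1$, and only those
with $zz'\ll1/H$ are affected. The shortest vectors of these two lattices
come from some $(n_1,n_3)\in\Lambda_t$ and
$(n_4,n_2)\in\Lambda_{\rho t}$. We have $|n_j|\ll H^2\sqrt q$, hence
$|n_j|<q$, and so no $n_j$ is zero. The vector $(n_3n_4,n_1n_2)$ belongs
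to~$\Lambda_\rho$, and it lies in a box, independent of~$t$, of area
$\ll(qzz')^2$. It determines $t$ up to $O(q^\eps)$ possibilities. By
\eqref{eq-box}, these $t$ contribute in absolute value
$$
\ll\frac{q^{\eps}}{qzz'}\Bigl(q(zz')^2+\frac{qzz'}{s(\rho)^{1/2}}\Bigr)
\ll q^{\eps}(H^{-1}+s(\rho)^{-1/2}).
$$

Finally we apply Theorem~\ref{th-mix} to $E_r^\flat\circ b$ and
$E_{r'}^\flat\circ b'$. Composition with $b$ or $b'$ preserves means and
$L^2$-norms, and multiplies Lipschitz norms by at most $H^4$. By
\eqref{eq-trunc}, we conclude that
$$
C(y)\ll q^{\eps}(s(\rho)^{-1/5}+H^{-1})+H^{10}q^{-\delta_0}.
$$
Since $H^{11}\leq q^{\delta_0}$, this proves \eqref{eq-goal}, and
Theorem~\ref{th-2} follows. \qed

\section{Proof of Theorem~\ref{th-1} and of Corollary~\ref{cor-coset}}

We write the arguments for $M(\rho)$; they are identical for
$M_{f,g}(\rho)$.

\subsection{Toroidal moments}

By orthogonality, we have
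\begin{equation}\label{eq-roots}
  \frac1{q-1}\sum_{\chi\mods q}|L(\demi,\chi^a)|^4=\sum_{\rho^a=1}M(\rho).
\end{equation}
The terms with $\rho=\pm1$ add up to the same average for $a=1$ or $a=2$,
according to the parity of~$a$. These are the moments over all
characters and over even characters. They are equal to $P(\log q)$, up to
a fixed negative power of~$q$, by Young's theorem~\cite{young}. For cusp
forms, the corresponding formulas, with main term $P_{f,g}(\log q)$, are
proved in~\cite{KMS,moments}.

Let $\rho^a=1$ with $\rho\not=\pm1$, and let $(m,n)\in\Lambda_\rho$ attain
the height. Then $m\not=\pm n$, so $m^a-n^a$ is a non-zero multiple
of~$q$. Hence $s(\rho)\geq(q/2)^{1/a}$, and Theorem~\ref{th-2} gives
$M(\rho)\ll q^{-c/a}$. \qed

\subsection{Cosets}

Let $C$ be a coset of the subgroup of index $d\leq q^c$, where
$c=\min(\delta,1/50)$, and let $\chi_0\in C$. By orthogonality and
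Theorem~\ref{th-2},
$$
\frac1{|C|}\sum_{\chi\in C}|L(\demi,\chi)|^4
=\sum_{\rho^d=1}\bar\chi_0(\rho)M(\rho)
\ll1+q^\eps\sum_{\rho^d=1}s(\rho)^{-1/5}.
$$
It suffices to show that the number $n(S)$ of $d$-th roots of unity of
height at most $S$ is $\ll q^{2\eps}S^{1/5}$. This is clear if
$S\leq q^\eps$, since $n(S)\ll S^2$, and if $S\geq q^{1/10}$, since
$n(S)\leq d$.

For the other values we argue as in~\cite{BKS,MS}. Let $k$ be the largest
integer with $S^k\leq q^{1/3}$. Then $3\leq k\leq1/\eps$ and
$S^k\geq q^{1/4}$. By~\cite[Cor.\,3]{BKS}, if $\mathscr A$ is a set of
positive fractions with numerators and denominators at most~$S$, then its
$k$-fold product set has $\gg_{k,\eps}S^{-\eps}|\mathscr A|^k$ elements.
At least $n(S)/2$ of our roots of unity are represented by fractions of
the same sign. Distinct $k$-fold products of these remain distinct
modulo~$q$, as $2S^{2k}<q$, and they are $d$-th roots of unity. Hence
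$n(S)\ll q^\eps d^{1/k}\leq q^\eps S^{4c}$, as required. \qed

\begin{remark}
  If $c>0$ is small enough, then for all but $O(Q^{1/2})$ primes
  $q\in[Q,2Q]$ the formulas of Theorem~\ref{th-1} hold with error term
  $O(q^{-c})$, uniformly for $a\leq q^c$. Indeed, only $O(Q^{1/5+2c})$
  of these primes divide a non-zero integer $m^a-n^a$ with
  $|m|,|n|\leq Q^{1/10}$ and $a\leq(2Q)^c$. For the other primes, every
  $\rho\not=\pm1$ in \eqref{eq-roots} has height at least $Q^{1/10}$.
\end{remark}

\end{document}
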